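\documentclass[10pt]{article}
\usepackage{amssymb,amsmath,amsthm,fullpage,enumitem}
\setlist[enumerate]{leftmargin=2em}
\setlist[itemize]{leftmargin=1.5em}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\nrm}[1]{\Vert#1\Vert}
\newcommand{\rd}{\partial}
\newcommand{\nb}{\nabla}
\newcommand{\tht}{\theta}
\newcommand{\vt}{\vartheta}
\newcommand{\eps}{\varepsilon}
\newcommand{\dlt}{\delta}
\newcommand{\gmm}{\gamma}
\newcommand{\Gmm}{\Gamma}
\newcommand{\kp}{\kappa}
\newcommand{\bbR}{\mathbb R}
\newcommand{\calR}{\mathcal R}

\begin{document}

\title{Generic loss of H\"older regularity for the SQG equation}
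\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that for generic initial data in $H^s(\bbR^2)$ with $1<s<2$, and even for generic data lying in all of these spaces, no weak solution of the inviscid SQG equation stays in $C^\gmm$ with $\gmm>\frac12$, on any open set and for any length of time. Solutions which are transported by homeomorphisms lose all H\"older regularity, and all Sobolev regularity above $H^{1/2}$.
\end{abstract}

\section{Introduction}

The surface quasi-geostrophic (SQG) equation models the temperature at the boundary of a rapidly rotating stratified fluid. On the plane it reads
\begin{equation}\label{eq:SQG}
\rd_t\tht+u\cdot\nb\tht=0,\qquad u=u[\tht]:=\nb^\perp(-\Delta)^{-1/2}\tht=K*\tht,
\end{equation}
where $\nb^\perp=(-\rd_2,\rd_1)$, $K=\nb^\perp G$ and $G(x)=\frac1{2\pi|x|}$. We shall prove that, just below the Lipschitz class, a typical initial datum loses a large amount of regularity immediately and everywhere, whichever weak solution one selects.

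Let us recall what is known. The equation is locally well-posed in $H^s$ for $s>2$ and in $C^{1,\alpha}\cap L^2$ (see \cite{CMT,Wu}). Every $L^2$ datum has a global weak solution, that is, a distributional solution in $L^\infty_tL^2_x$ (Resnick \cite{Res}). The critical spaces are ill-posed: see Elgindi--Masmoudi \cite{EM} for $W^{1,\infty}$, and C\'ordoba--Mart\'inez-Zoroa \cite{CM} and Jeong--Kim \cite{JK} for $H^2$. The paper \cite{CM} also gives non-existence in $H^s$ for $\frac32<s<2$.

These results leave open how much regularity can be lost. For the 2D Euler equations, Jeong \cite{J} constructed Yudovich solutions whose Sobolev regularity deteriorates continuously in time. He asked for an extension to SQG, pointing out that the lack of a Yudovich theory calls for a different strategy. C\'ordoba, Mart\'inez-Zoroa and O\.za\'nski then obtained an instantaneous jump of regularity for Euler \cite{CMO1}, and continuous loss for SQG when $\frac32<s<2$ \cite{CMO2}. Very recently, Chen, Miao and Xie \cite{CMX} found for each $1<s<2$ a datum in $H^s$ with a solution that leaves $H^\sigma$ for all
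\[
\sigma>\sigma_*(s)=\frac{s(3-s)}{1+2s-s^2}.
\]
Their solution is unique in a class of classical solutions. It remains H\"older continuous, and the gap $s-\sigma_*(s)$ closes as $s\to2$.

Throughout, $X$ denotes either $H^s(\bbR^2)$ with $1<s<2$, or the Fr\'echet space $H^{2-}:=\bigcap_{s<2}H^s(\bbR^2)$. Functions in $H^{2-}$ belong to $C^\beta$ for every $\beta<1$. A property is \emph{generic} if it holds on a dense $G_\dlt$ subset of $X$. Our first result concerns all weak solutions.

\begin{theorem}\label{thm:weak}
For generic $\tht_0\in X$, every weak solution of \eqref{eq:SQG} with datum $\tht_0$ satisfies
\[
\tht\notin L^\infty([0,T];C^\gmm(B))
\]
for every $T>0$, every ball $B$ and every $\gmm>\frac12$.
\end{theorem}

The exponent $\frac12$ enters only to rule out reconnection of level sets. Solutions without reconnection lose much more. To describe them, we call $(t,x)\mapsto\Phi_t(x)$ a \emph{flow} with velocity $v\in L^\infty([0,T]\times\bbR^2)$ if it is continuous, each $\Phi_t$ is an area-preserving homeomorphism of $\bbR^2$, and $\Phi_t(x)=x+\int_0^tv(t',\Phi_{t'}(x))\,dt'$ for almost every $x$ and all $t$.

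\begin{definition}\label{def:Lag}
Let $B$ be a ball, and let $\tht\in L^\infty([0,T];L^2(\bbR^2))$ be continuous on $[0,T]\times B$. We say that $\tht$ is a \emph{Lagrangian solution in $B$} with datum $\tht_0$ and speed $M$ if, for every $\nu>0$, there is a flow with velocity $|v|\le M$ such that
\[
\nrm{v-u[\tht]}_{L^1([0,T];L^2(B))}\le\nu,\qquad |\tht(t,\Phi_t(x))-\tht_0(x)|\le\nu\quad\text{whenever }\operatorname{dist}(x,B^c)>Mt .
\]
\end{definition}

This includes every continuous solution with bounded velocity that is transported by a flow of its own velocity. Further examples are given in \ref{subsec:Lag}.

\begin{theorem}\label{thm:Lag}
For generic $\tht_0\in X$ the following holds for every $T>0$ and every ball $B$. If $\tht$ is a Lagrangian solution in $B$ on $[0,T]$ with datum $\tht_0$, then
\[
\sup_{0\le t\le T}\nrm{\tht(t)}_{W^{\sigma,p}(B)}=+\infty\qquad\text{whenever } 1<p<\infty,\quad \tfrac1p<\sigma<1 .
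\]
In particular, $\tht$ is unbounded in $C^\gmm(B)$ for every $\gmm>0$, and in $H^\sigma(B)$ for every $\sigma>\frac12$.
\end{theorem}

Theorem \ref{thm:Lag} applies to the usual approximation scheme. Let $\rho_k$ be a standard mollifier at scale $1/k$, and let $\tht^k$ be the global solution of
\begin{equation}\label{eq:reg}
\rd_t\tht^k+(\rho_k*u[\tht^k])\cdot\nb\tht^k=0,\qquad\tht^k(0)=\tht_0 .
\end{equation}

\begin{corollary}\label{cor:reg}
For generic $\tht_0\in X$, we have $\sup_{t\le T}\nrm{\tht^k(t)}_{C^\gmm(B)}\to\infty$ as $k\to\infty$, for every $T>0$, every ball $B$ and every $\gmm>0$.
\end{corollary}

\begin{remark}\label{rem}
Some comments are in order.
\begin{itemize}
\item Theorem \ref{thm:weak} involves no uniqueness class, and by \cite{Res} the solutions in question exist. For $X=H^{2-}$ it gives a drop from $C^{1-}$ to at most $C^{1/2}$, and from $H^{2-}$ to at most $H^{3/2}$.
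\item There is a compactly supported $\tht_0\in H^{2-}$, smooth outside the origin, for which all three conclusions hold in every ball containing the origin.
\item We do not know whether Theorem \ref{thm:weak} holds for $\gmm\le\frac12$. Nor do we claim that generic data have Lagrangian solutions: Theorem \ref{thm:Lag} says that they have no regular ones. The norms are shown to be unbounded near $t=0$, not infinite at each positive time.
\end{itemize}
\end{remark}

The constructions in \cite{CMO1,CMO2,CMX} follow an explicit approximate solution, which has to be controlled in strong norms. We do not control the solution in any such norm. We insert into the datum a small pair of opposite vortices which runs rapidly around a circle. Conservation of energy keeps the pair coherent, and the braid that it forms with nearby particles forces the level sets to stretch faster than any fixed power of the number of turns.

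The principle that a braid of stirrers forces stretching, whatever the rest of the fluid does, is due to Boyland, Aref and Stremler \cite{BAS}. The braids we use are point-pushing maps, as studied by Kra \cite{Kra}. The use of energy to keep a vortex concentrated goes back to Turkington \cite{Tur}. For the 2D Euler equations, winding of trajectories was used to create small scales in \cite{DEJ}, and a Baire argument in \cite{AS}.

\subsection*{Organization of the paper}

Section \ref{sec:ex} gives examples of Lagrangian solutions and explains the stirring mechanism in a point vortex model. Section \ref{sec:proof} transfers this mechanism to \eqref{eq:SQG} and proves the theorems.

\section{Examples}\label{sec:ex}

\subsection{Lagrangian solutions}\label{subsec:Lag}

The next lemma reduces Theorem \ref{thm:weak} and Corollary \ref{cor:reg} to Theorem \ref{thm:Lag}.

\begin{lemma}\label{lem:Lag}
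Let $\tht_0\in X$, and let $B'\Subset B$ be balls.
\begin{enumerate}[label=(\roman*)]
\item A weak solution in $L^\infty([0,T];C^\gmm(B))$ with $\gmm>\frac12$ is Lagrangian in $B'$.
\item If a subsequence of the solutions of \eqref{eq:reg} is bounded in $L^\infty([0,T];C^\gmm(B))$ for some $\gmm>0$, then there is a Lagrangian solution in $B'$ with datum $\tht_0$ which belongs to $L^\infty([0,T];C^\gmm(B'))$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume $\gmm<1$. Take a ball $B''$ with $B'\Subset B''\Subset B$. On compact subsets of $B$, the $C^\gmm$ norm of $u[f]$ is controlled by $\nrm{f}_{C^\gmm(B)}+\nrm f_{L^2}$.

In case (i), take the representative of $\tht$ that is weakly continuous in time; it is continuous on $[0,T]\times B$. Put $\tht^k=\rho_k*\tht$ and $v^k=\rho_k*u$. The commutator estimate of Constantin--E--Titi \cite{CET} gives
\[
\rd_t\tht^k+v^k\cdot\nb\tht^k=\nb\cdot\big(v^k\tht^k-\rho_k*(u\tht)\big)=O(k^{1-2\gmm})\qquad\text{on }[0,T]\times B''.
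\]

In case (ii), put $v^k=\rho_k*u[\tht^k]$. The functions $\tht^k$ are bounded in $L^\infty_tL^2_x$, and $v^k\tht^k$ is bounded in $L^\infty_tL^1_x$. Hence a subsequence converges to some $\tht$ weakly in $L^2$, uniformly in time. By the H\"older bounds, $\tht^k\to\tht$ uniformly on $[0,T]\times B''$, and $v^k(t)\to u[\tht(t)]$ uniformly on $B''$ for each $t$.

In both cases the fields $v^k$ are smooth in $x$, divergence free and uniformly bounded on $B''$. They converge to $u[\tht]$ in $L^1_tL^2(B'')$, and the variation of $\tht$ along their trajectories in $B''$ tends to zero uniformly. Write $v^k=\nb^\perp\psi^k$, with $\psi^k$ vanishing at the center of $B''$, and take $\chi\in C_c^\infty(B'')$ equal to $1$ on $B'$. The flows of $\nb^\perp(\chi\psi^k)$ satisfy Definition \ref{def:Lag}.
\end{proof}

\subsection{A vortex pair in a shear flow}\label{subsec:pair}

Fix an integer $n\ge1$ and let $m$ be large depending on $n$. Until the end of \ref{subsec:stir}, the constants in $C$ and $O(\cdot)$ may depend on $n$ but not on $m$. Set
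\[
\kp=m^{-4},\qquad\Gmm=2\pi m\kp^2,\qquad\Gmm_1=(1+\kp)\Gmm,\qquad\Gmm_2=-\Gmm .
\]
Two point vortices with strengths $\Gmm_1,\Gmm_2$ in the shear flow $Ax=(-2x_2,0)$ move with the velocities
\[
V_i(z)=Az_i+\Gmm_jK(z_i-z_j),\qquad\{i,j\}=\{1,2\}.
\]
We start them at $z_1^0=-e_2$ and $z_2^0=-(1+\kp)e_2$.

\begin{lemma}\label{lem:pair}
Let $T\le4n$. Let $z_1,z_2$ be Lipschitz curves on $[0,T]$ with $z_i(0)=z_i^0$ and $|\dot z_i-V_i(z)|\le m^{-10}$. Then
\[
|z_1|=1+O(m^{-1}),\qquad |\dot z_1|\le Cm,\qquad\tfrac{d}{dt}\arg z_1=-m+O(1),\qquad z_1-z_2=-\kp\big(z_1+O(m^{-6})\big).
\]
\end{lemma}

\begin{proof}
The center of vorticity $Z=z_1+(z_1-z_2)/\kp$ satisfies $Z(0)=0$ and $\dot Z=AZ+O(m^{-6})$. So $Z=O(m^{-6})$, which is the last claim. As long as $\frac12\le|z_1|\le2$, it follows that
\[
\dot z_1=Az_1-m\frac{z_1^\perp}{|z_1|^3}+O(m^{-5})=\nb^\perp h(z_1)+O(m^{-5}),\qquad h(x)=\frac m{|x|}+x_2^2 .
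\]
Hence $h(z_1)=m+O(1)$, and the other claims follow.
\end{proof}

Thus the pair runs around the unit circle with angular speed close to $m$, while its effect on most particles is negligible. The shear carries particles at height $\frac12$ through this circle, one after another. The pair then winds about $m$ times around each of them in turn. A single shear stretches a curve by a factor proportional to time, but these successive twists multiply. To state this, let
\[
\calR_a=[-2-a,2+a]\times[\tfrac12-a,\tfrac12+a],\qquad\tfrac15\le a\le\tfrac25 .
\]

\begin{lemma}\label{lem:top}
Let $\Phi_t$, $0\le t\le4n$, be an isotopy of the plane with $\Phi_0=\mathrm{id}$. Let $q,p_0,\dots,p_{n+1}$ be distinct trajectories of $\Phi$, and let $0=t_0<\dots<t_n\le4n$. Assume that
\begin{enumerate}[label=(\roman*)]
\item $|p_j(t)-(4j-2-t,\frac12)|\le10^{-2}$ and $|q(t)|\le1+10^{-2}$ for all $j$ and $t$;
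\item $|t_j-4j|\le10^{-2}$ and $|q(t_j)+e_2|\le10^{-2}$ for $0\le j\le n$;
\item the vector $q-p_j$ makes at least $m/8$ net turns during $[t_{j-1},t_j]$, for $1\le j\le n$.
\end{enumerate}
Then each $\rd\calR_a$ contains at least $(m/10)^n$ disjoint open arcs having one endpoint on $\Phi_{t_n}(\rd\calR_{1/5})$ and the other on $\Phi_{t_n}(\rd\calR_{2/5})$.
\end{lemma}

\begin{proof}
We use standard facts on mapping class groups of punctured surfaces \cite{FM}. Write $i(\cdot,\cdot)$ for the geometric intersection number and $T_\alpha$ for the Dehn twist about $\alpha$. For essential simple closed curves, \cite[Proposition 3.4]{FM} gives
\begin{equation}\label{eq:twist}
\big|\,i(T_\alpha^k\beta,\beta')-|k|\,i(\alpha,\beta)\,i(\alpha,\beta')\big|\le i(\beta,\beta').
\end{equation}

Translate the picture at time $t$ by $te_1$. Then $p_j$ stays close to $p_j^*=(4j-2,\frac12)$. At each time $t_j$ we close up the motion: we move each $p_l$ straight to $p_l^*$, move $q$ to the line $\{x_2=-1\}$, and slide it along this line to $q^*=-e_2$. These corrections are realized by isotopies supported within $\frac1{20}$ of the line and of the points $p_l^*$. They do not touch the rectangles $\rd\calR_a$ at time $0$, or their translates at time $t_n$.

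During $[t_{j-1},t_j]$, including the corrections, $q$ stays in the union of the line and the rectangle $[4j-5.1,4j+1.1]\times[-1.1,1.1]$. This set is simply connected, and it stays away from $p_l$ for $l\ne j$. So the braid of this time interval is a power of the loop which takes $q^*$ along the line and once around $p_j^*$. By the description of point-pushing maps in \cite[Section 4.2]{FM}, its mapping class is $T_{\alpha_j}^{k_j}$, where $\alpha_j$ is a simple closed curve enclosing exactly $q^*$ and $p_j^*$. By (iii), $|k_j|\ge m/9$.

Let $\beta_0$ be the class of $\rd\calR_{1/5}$, which encloses $p_0^*$ and $p_1^*$. Put $\beta_j=T_{\alpha_j}^{k_j}\beta_{j-1}$, so that $\beta_n$ is the class of the image of $\rd\calR_{1/5}$ at time $t_n$. Let $\alpha_{n+1}$ be the common class of the curves $\rd\calR_a+t_ne_1$, which enclose $p_n^*$ and $p_{n+1}^*$. If the sets of punctures enclosed by two curves are neither disjoint nor nested, the curves meet at least twice. Hence $i(\beta_0,\alpha_1)\ge2$ and $i(\alpha_j,\alpha_{j+1})\ge2$.

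Set $\Pi_j=|k_1\cdots k_j|$ and $\Pi_0=1$. By \eqref{eq:twist} and induction, $i(\beta_j,\alpha_l)\le C\Pi_j$ for all $j$ and $l$. Assuming $i(\beta_{j-1},\alpha_j)\ge\Pi_{j-1}$, we obtain from \eqref{eq:twist} that
\[
i(\beta_j,\alpha_{j+1})\ge2|k_j|\Pi_{j-1}-C\Pi_{j-1}\ge\Pi_j
\]
for large $m$. Therefore $i(\beta_n,\alpha_{n+1})\ge(m/10)^n$.

Finally, return to the original coordinates. The curves $\Phi_{t_n}(\rd\calR_{1/5})$ and $\Phi_{t_n}(\rd\calR_{2/5})$ bound an annulus free of punctures, whose core represents $\beta_n$. Suppose that exactly $k$ arcs of $\rd\calR_a$ cross the open annulus from one side to the other. In product coordinates on the annulus, straighten these arcs and push the other arcs off the core. This produces a curve homotopic to $\rd\calR_a$ which meets the core $k$ times. So $k\ge i(\beta_n,\alpha_{n+1})$.
\end{proof}

\section{Proof}\label{sec:proof}

\subsection{Preliminaries}

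We write $\nrm\cdot_p$ for the $L^p(\bbR^2)$ norm, and
\[
H(f,f')=\iint G(x-x')f(x)f'(x')\,dx\,dx',\qquad H(f)=H(f,f).
\]
We shall use $\nrm{u[f]}_p\le C_p\nrm f_p$ for $1<p<\infty$, and the bounds
\begin{equation}\label{eq:HLS}
H(|f|)\le C\nrm f_{4/3}^2,\qquad\nrm{G*f}_\infty\le C\nrm f_\infty|\operatorname{supp}f|^{1/2}.
\end{equation}
By the Riesz rearrangement inequality, $H(f)$ does not decrease when $f\ge0$ is replaced by its symmetric decreasing rearrangement (see \cite{LL}). For bounded, compactly supported $f$ and a test function $\zeta$, the oddness of $K$ gives the familiar symmetrization (see \cite{Sch})
\begin{equation}\label{eq:sym}
\int f\,u[f]\cdot\nb\zeta\,dx=\frac12\iint\big(\nb\zeta(x)-\nb\zeta(x')\big)\cdot K(x-x')f(x)f(x')\,dx\,dx' .
\end{equation}

\begin{lemma}\label{lem:energy}
Let $\Phi$ be a flow with velocity $v$, let $g\in C_c(\bbR^2)$, and put $\vt(t)=g\circ\Phi_t^{-1}$. If $v=u[\vt]+b+e$ on the support of $\vt$, then
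\[
\Big|\frac d{dt}H(\vt)\Big|\le\nrm{\nb b}_\infty H(|\vt|)+2\nrm\vt_\infty\nrm\vt_2\nrm e_2 .
\]
\end{lemma}

\begin{proof}
We have $\rd_t\vt+\nb\cdot(v\vt)=0$ in distributions, and $\psi=G*\vt$ satisfies $\nrm{\nb\psi}_2=\nrm\vt_2$. By mollification, $\frac d{dt}H(\vt)=2\int\vt\,v\cdot\nb\psi$. Now $u[\vt]\cdot\nb\psi=0$. The term with $b$ equals $\iint(b(x)-b(x'))\cdot\nb G(x-x')\vt(x)\vt(x')$, and $|x||\nb G(x)|=G(x)$. The term with $e$ is estimated by the Cauchy--Schwarz inequality.
\end{proof}

The \emph{median} of an integrable $\mu\ge0$ is the point whose coordinates are the smallest medians of the two marginals of $\mu$.

\begin{lemma}\label{lem:conc}
Let $\mu_*\ge0$ be bounded, radially nonincreasing and supported in $\overline{B(0,\dlt)}$, with integral $\omega>0$. Let $\mu$ be a rearrangement of $\mu_*$ with median $y$, and assume $H(\mu)\ge H(\mu_*)-\mathcal D$. Then, with an absolute constant,
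\[
\int_{|x-y|>\lambda}\mu\,dx\le C\dlt\Big(\frac{\mathcal D}\omega+\frac\omega\lambda\Big)\qquad\text{for all }\lambda>0 .
\]
\end{lemma}

\begin{proof}
Cut $\mu$ along the line $x_1=c$ into a left part $\mu'$ and a right part $\mu''$, with integrals $\omega'$ and $\omega''$. Their symmetric decreasing rearrangements are supported in discs of radius $\dlt$. Placing these discs side by side gives another rearrangement of $\mu_*$, in which any two points are at distance at most $4\dlt$. By the Riesz inequality,
\[
H(\mu_*)\ge H(\mu')+H(\mu'')+\frac{\omega'\omega''}{4\pi\dlt},\qquad\text{so}\qquad\frac{\omega'\omega''}{4\pi\dlt}\le\mathcal D+2H(\mu',\mu'').
\]
Two points $x,x'$ are separated for a set of $c$ of length at most $|x-x'|$. Hence $\int_\bbR H(\mu',\mu'')\,dc\le\omega^2$, and some $c\in(y_1,y_1+\frac\lambda2)$ has $H(\mu',\mu'')\le2\omega^2/\lambda$. For this $c$ we have $\omega'\ge\omega/2$, which bounds the mass in $\{x_1>y_1+\frac\lambda2\}$ as claimed. The other three half-planes are treated in the same way.
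\end{proof}

\subsection{Stirring at unit scale}\label{subsec:stir}

The important point in the next statement is that $C_0$ does not depend on $n$. We write $B_R=B(0,R)$.

\begin{proposition}\label{prop:stir}
There is an absolute constant $C_0\ge1$ such that, for every $n$ and all sufficiently large $m$, there exists $g\in C_c^\infty(B_R)$, with $R=m^{C_0}$ and $\nrm g_{H^2}\le m^{C_0}$, having the following property.

Let $\Phi$ be a flow on $[0,4n]$ with velocity $v$, and put $\vt(t)=g\circ\Phi_t^{-1}$. Assume that
\[
v=u[\vt]+b+e\quad\text{on }B_R\cup\Phi_t(B_R),\qquad b(t,0)=0,\qquad\nrm{\nb b}_{L^\infty_{t,x}}+\nrm e_{L^1_tL^2_x}\le m^{-C_0}.
\]
Then there are a time $t_*\le4n$ and a rigid motion $\mathcal Q$, with $\mathcal Q\calR_{2/5}\subset B_R$, such that each curve $\mathcal Q\rd\calR_a$ contains at least $(m/10)^n$ disjoint open arcs at whose endpoints the values of $\vt(t_*)$ differ by at least $m^{-C_0}$.
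\end{proposition}

\begin{proof}
In addition to the parameters of \ref{subsec:pair}, we set
\[
\eta=m^{-5},\qquad\eps=m^{-N},\qquad D=\eps^{-2},\qquad\dlt=\eps^{40},\qquad C_0=200N .
\]
The letter $P$ stands for quantities of the form $Cm^l$, where the exponent $l$ is absolute and, in particular, independent of $N$. Only finitely many such quantities occur. We fix the absolute constant $N$ so large that $P\sqrt\eps\le m^{-20}$ for all of them, once $m$ is large.

\medskip\noindent\textit{Step 1: the datum.}
Let $\varphi\ge0$ be smooth, radially nonincreasing and supported in $B_1$, with integral $1$. Its velocity has the form $\Omega_0(|x|)x^\perp$, where $\Omega_0(r)\sim-\frac1{2\pi r^3}$ as $r\to\infty$. So we can fix $\varrho>4$ and a real number $c_0$ such that $\Omega=c_0\Omega_0$ satisfies $\varrho\,\Omega'(\varrho)=2$. The steady solution
\[
g_0(x)=c_0D\varphi(x/D),\qquad u[g_0](x)=\Omega(|x|/D)x^\perp,
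\]
will supply the shear. We use \emph{local coordinates}, obtained by passing to the frame which rotates with angular velocity $\Omega(\varrho)$ and then placing the origin at $\varrho De_2$. In these coordinates, $u[g_0]$ and the rotation of the frame together contribute the velocity
\begin{equation}\label{eq:shear}
\big(\Omega(|x+\varrho De_2|/D)-\Omega(\varrho)\big)(x+\varrho De_2)^\perp=Ax+O(D^{-1})\qquad\text{for }|x|\le4n+10 .
\end{equation}
In local coordinates at time $0$, define
\[
g_i(x)=\Gmm_i\dlt^{-2}\varphi\big((x-z_i^0)/\dlt\big)\quad(i=1,2),\qquad g_3=\eps\chi,
\]
where $\chi$ is a fixed smooth function with $\chi=1$ on $\calR_{1/5}$ and $\chi=0$ outside $\calR_{2/5}$. Let $g=g_0+g_1+g_2+g_3$. Then $g\in C_c^\infty(B_R)$ and $\nrm g_{H^2}\le C\dlt^{-3}\le m^{C_0}$. Moreover,
\begin{equation}\label{eq:dye}
g=\eps\ \text{ on }\rd\calR_{1/5},\qquad g=0\ \text{ on }\rd\calR_{2/5}.
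\end{equation}
We write $\vt_i(t)=g_i\circ\Phi_t^{-1}$ for $0\le i\le3$.

\medskip\noindent\textit{Step 2: the vortices stay concentrated.}
We have $\nrm\vt_\infty\nrm\vt_2+H(|\vt|)\le C\dlt^{-3}$ and $m^{-C_0}=\dlt^5$. So Lemma \ref{lem:energy} gives $H(\vt(t))=H(g)+O(1)$. By \eqref{eq:HLS}, the terms of $H(\vt)$ that contain $\vt_0$ or $\vt_3$ are $O(D^2\cdot D^3)$. The interaction $H(\vt_1,\vt_2)$ is $O(1)$ at time $0$, and it is always nonpositive because the vortices have opposite signs. Hence
\[
H(\vt_1)+H(\vt_2)\ge H(g_1)+H(g_2)-CD^5 .
\]
Since $H(\vt_i)\le H(g_i)$ for $i=1,2$, each of the two deficits is at most $CD^5=C\eps^{-10}$.

Let $y_i(t)$ be the median of $|\vt_i(t)|$ in local coordinates, and let $\vt_i^c$ be the restriction of $\vt_i$ to $B(y_i,\eps)$. Lemma \ref{lem:conc}, together with $\nrm{\vt_i}_\infty\le\dlt^{-2}$, gives
\begin{equation}\label{eq:leak}
\nrm{\vt_i-\vt_i^c}_1\le P\eps^{30},\qquad\nrm{\vt_i-\vt_i^c}_{4/3}\le P\eps^{\frac{90}4-20}\le P\eps\qquad(i=1,2).
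\end{equation}
We have $y_i(0)=z_i^0$. The function $\vt_i(t)$ is continuous in time in $L^1$, and most of its mass lies in $B(y_i(t),\eps)$. Therefore $|y_i(t')-y_i(t)|\le2\eps$ for all $t'$ sufficiently close to $t$.

\medskip\noindent\textit{Step 3: the shear persists.}
Define
\[
z_i(t)=z_i^0+\int_0^tV_i(y(t'))\,dt' ,
\]
and let $T_*\le4n$ be the largest time such that, on $[0,T_*)$,
\begin{equation}\label{eq:boot}
|y_i-z_i|\le\eta/4,\qquad|z_i|\le2,\qquad|z_1-z_2|\ge\kp/2 .
\end{equation}
By Step 2, $T_*>0$. In this step and the next we take $t<T_*$.

For the moment we use the original coordinates. Let $\phi=\vt_0-g_0$. Along almost every trajectory,
\[
\phi(t,\Phi_t(x))=-\int_0^t(v\cdot\nb g_0)(t',\Phi_{t'}(x))\,dt' .
\]
Here $\nb g_0$ is bounded, supported in $B_D$, and orthogonal to $u[g_0]$. As $\Phi_t$ preserves area,
\[
\nrm{\phi(t)}_{4/3}\le C\int_0^t\nrm{u[\phi+\vt_1+\vt_2+\vt_3]+b+e}_{L^{4/3}(B_D)}\,dt' .
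\]
The cores $\vt_i^c$ lie at distance at least $D$ from $B_D$, so they contribute at most $CD^{-2}D^{3/2}=C\eps$. The contributions of $\vt_i-\vt_i^c$, $\vt_3$, $b$ and $e$ are at most $P\eps$. Gronwall's inequality gives $\nrm\phi_{4/3}\le P\eps$. We conclude that
\begin{equation}\label{eq:decomp}
\Theta:=\vt-g_0=\vt_1^c+\vt_2^c+\Theta_r,\qquad\nrm{\Theta_r}_{4/3}\le P\eps .
\end{equation}

From now on we work in local coordinates. On the ball $\mathcal B=\{|x|\le4n+10\}$ we have $\vt=\Theta$, and by \eqref{eq:shear},
\begin{equation}\label{eq:v}
v=Ax+u[\Theta]+e+O(\eps).
\end{equation}

\medskip\noindent\textit{Step 4: motion of the vortices.}
Let $\zeta$ be a smooth vector field with $\zeta(x)=x$ on $B_\eta$, supported in $B_{2\eta}$, and with $\nrm\zeta_{C^2}\le P$. Consider
\[
I_i(t)=\int\Theta(t,x)\,\zeta(x-z_i(t))\,dx .
\]
Then $I_i(0)=0$. By \eqref{eq:leak}--\eqref{eq:decomp} and $\eta\ll\kp$, we have $I_i=\Gmm_i(y_i-z_i)+O(P\eps)$. The transport equation, \eqref{eq:v} and \eqref{eq:sym} give
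\[
\dot I_i=\int\Theta\,D\zeta(x-z_i)\big(Ax-\dot z_i+e+O(\eps)\big)\,dx+\iint\mathcal K(x,x')\Theta(x)\Theta(x')\,dx\,dx',
\]
where
\[
\mathcal K(x,x')=\tfrac12\big(D\zeta(x-z_i)-D\zeta(x'-z_i)\big)K(x-x').
\]
The first integral equals $\Gmm_i(Ay_i-\dot z_i)+O(P\eps+P\dlt^{-1}\nrm e_2)$.

In the second integral we insert \eqref{eq:decomp}. The matrix $D\zeta(\cdot-z_i)$ is constant within distance $\eta/2$ of either core. Hence the self-interaction of each core vanishes, and $\nrm{\mathcal K(x,\cdot)}_4\le P$ whenever $x$ lies in a core. So the interaction of a core with $\Theta_r$ is $O(P\eps)$. Since $|\mathcal K|\le P/|x-x'|$, the self-interaction of $\Theta_r$ is $O(P\eps^2)$ by \eqref{eq:HLS}. The interaction of the two cores is $\Gmm_i\Gmm_jK(y_i-y_j)+O(P\eps)$.

Altogether,
\[
\dot I_i=\Gmm_i\big(V_i(y)-\dot z_i\big)+O(P\eps+P\dlt^{-1}\nrm e_2),
\]
and the first term vanishes by the definition of $z_i$. Integrating in time, we obtain
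\begin{equation}\label{eq:z}
|y_i-z_i|\le P\eps,\qquad\text{and hence}\qquad|\dot z_i-V_i(z)|\le P\eps .
\end{equation}
Lemma \ref{lem:pair} now applies. Together with \eqref{eq:z}, it improves all the bounds in \eqref{eq:boot} by a margin much larger than the possible jumps of $y_i$. Thus $T_*=4n$.

\medskip\noindent\textit{Step 5: choice of trajectories.}
For $x\in\mathcal B$ with $|x-z_1|,|x-z_2|\ge\eta/2$, define $w$ by
\[
v=Ax+\Gmm_1K(x-z_1)+\Gmm_2K(x-z_2)+w,
\]
and set $w=0$ elsewhere. By \eqref{eq:leak}, \eqref{eq:decomp}, \eqref{eq:v} and \eqref{eq:z}, we have $\nrm w_{L^1_{t,x}}\le P\eps$. Call $x$ \emph{good} if its trajectory solves the ODE and $\int_0^{4n}|w(t,\Phi_t(x))|\,dt\le\sqrt\eps$. Since the flow preserves area, the points that are not good form a set of measure at most $P\sqrt\eps\le m^{-20}$.

We first find a particle which travels with the pair. Let $q(t)$ be the trajectory of a good point with $\eta\le|q(0)-z_1^0|\le2\eta$. Put $\xi=q-z_1$ and $d=z_1-z_2$. Then $|d|\simeq\kp$, and $\dot d=Ad+\kp\Gmm K(d)+O(P\eps)=O(m\kp)$. As long as $\eta/2\le|\xi|\le4\eta$, we have $\dot\xi=\nb^\perp_\xi\mathcal H+w+O(P\eps)$ with
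\[
\mathcal H(t,\xi)=\Gmm_1G(\xi)+\Gmm_2\big(G(d+\xi)-G(d)-\nb G(d)\cdot\xi\big)+\xi_2^2 .
\]
In this region,
\[
|\mathcal H-\Gmm_1G(\xi)|\le C\Gmm\eta^2\kp^{-3}+C\eta^2\le Cm^{-3}\frac\Gmm\eta,\qquad|\rd_t\mathcal H|\le C\Gmm\eta^2\kp^{-4}|\dot d|\le Cm^{-2}\frac\Gmm\eta,
\]
and $|\nb_\xi\mathcal H|\le P$. So $G(\xi(t))$ changes by $O(m^{-2}/\eta)$, and $\xi$ never leaves the region. In particular,
\begin{equation}\label{eq:q}
|q(t)-z_1(t)|\le4\eta\qquad\text{for }0\le t\le4n .
\end{equation}

Next we find particles which follow the shear. The curve $t\mapsto e^{-tA}z_1(t)$ has length at most $Cm$. Hence the points $x$ for which $|e^{tA}x-z_1(t)|\le m^{-2}$ at some time form a set of measure at most $C/m$. For $0\le j\le n+1$, choose a good point $x^j$ outside this set and within $10^{-4}/n$ of $(4j-2,\frac12)$. Put $p_j(t)=\Phi_t(x^j)$ and $\bar p_j(t)=e^{tA}x^j$. As long as $|p_j-\bar p_j|\le m^{-2}/4$, the velocity induced by the pair at $p_j$ is $O(\Gmm m^4)=O(m^{-3})$. By continuity,
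\begin{equation}\label{eq:p}
|p_j(t)-\bar p_j(t)|\le Cm^{-3},\qquad|\bar p_j(t)-z_1(t)|>m^{-2}\qquad\text{for }0\le t\le4n .
\end{equation}
Also, $\bar p_j(t)$ lies within $10^{-3}$ of $(4j-2-t,\frac12)$.

\medskip\noindent\textit{Step 6: winding.}
Let $t_j$ be the last time in $[0,4j]$ at which $z_1$ lies on the negative vertical axis. By Lemma \ref{lem:pair}, \eqref{eq:q} and \eqref{eq:p}, conditions (i) and (ii) of Lemma \ref{lem:top} hold. Moreover, $q-p_j$ and $z_1-\bar p_j$ make the same number of turns, up to $O(1)$.

Identify the plane with $\mathbb C$ and write $z_1-\bar p_j=z_1(1-\varsigma)$, where $\varsigma=\bar p_j/z_1\ne1$. The argument of $\varsigma$ increases at the rate $m+O(1)$. During $[t_{j-1},t_j]$, let $N_-$ and $N_+$ be the numbers of times that $\varsigma$ crosses $(0,1)$ and $(1,\infty)$, respectively. Up to $O(1)$, the factor $z_1$ makes $-(N_-+N_+)$ turns. The factor $1-\varsigma$ crosses the negative real axis exactly $N_+$ times, always counterclockwise, so it makes $N_++O(1)$ turns. Thus $z_1-\bar p_j$ makes $-N_-+O(1)$ turns.

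Since $|\varsigma|<1$ for $|t-(4j-2)|\le\frac12$, we have $N_-\ge m/7$. This proves condition (iii). The proposition now follows from Lemma \ref{lem:top} and \eqref{eq:dye}, with $t_*=t_n$ and with $\mathcal Q$ the change from local to original coordinates at that time.
\end{proof}

\subsection{Proof of the theorems}

We first shrink the construction and place it in a region where the datum is constant.

\begin{proposition}\label{prop:local}
Let $B=B(x_0,8r)$, $c\in\bbR$, $M\ge1$, $1<s<2$ and $\frac1p<\sigma<1$. There exist $\tilde g\in C_c^\infty(B(x_0,r))$, with arbitrarily small $H^s$ norm, and $\nu>0$ such that the following holds. Suppose that
\[
|\tht_0-c-\tilde g|\le\nu\quad\text{on }B(x_0,4r),
\]
and let $\tht$ be a Lagrangian solution in $B$ on $[0,1/M]$ with datum $\tht_0$, speed $M$, and $\nrm\tht_{L^\infty_tL^2_x}\le M$. Then $\nrm{\tht(t)}_{W^{\sigma,p}(B)}>M$ for some $t\le1/M$.
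\end{proposition}

\begin{proof}
Let $L=4C_0/(2-s)$ and fix an integer $n>L(p+1)$. In this proof, constants may depend on all of these fixed parameters, but not on $m$. For large $m$, take $g$ from Proposition \ref{prop:stir} and set
\[
\ell=m^{-L},\qquad\tau=m^{-2C_0},\qquad\nu=\ell^2m^{-2C_0},\qquad\tilde g(x)=\frac\ell\tau\,g\Big(\frac{x-x_0}\ell\Big).
\]
Then $\ell R\to0$ as $m\to\infty$, and $\nrm{\tilde g}_{H^s}\le C\ell^{2-s}\tau^{-1}\nrm g_{H^2}\le Cm^{-C_0}$.

Let $\Phi$ and $v$ be given by Definition \ref{def:Lag} for this $\nu$, and put $\tilde\vt(t)=\tilde g\circ\Phi_t^{-1}$. We only consider $t\le4n\tau$. For large $m$, such times satisfy $t\le1/M$, and no point has moved by more than $r$. So $\tilde\vt$ is supported in $B(x_0,2r)$, and
\begin{equation}\label{eq:close}
|\tht-c-\tilde\vt|\le2\nu\quad\text{on }B(x_0,3r).
\end{equation}
Let $\tht_{\rm far}$ be equal to $c$ on $B(x_0,3r)$ and to $\tht$ elsewhere. It is bounded in $L^2$ and constant on $B(x_0,3r)$. Hence $u[\tht_{\rm far}]$ is bounded and Lipschitz on $B(x_0,2r)$, uniformly in time. Extend it from this ball to a bounded Lipschitz field $\tilde b$ on the plane. By \eqref{eq:close} and Definition \ref{def:Lag},
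\[
v=u[\tilde\vt]+\tilde b+\tilde e\quad\text{on }B(x_0,2r),\qquad\nrm{\tilde e}_{L^1_tL^2_x}\le C\nu,
\]
where we set $\tilde e=0$ outside this ball.

Let $y(t)$ solve $\dot y=\tilde b(t,y)$ with $y(0)=x_0$, so that $|y-x_0|\le C\tau$. Change variables by $t=\tau t'$ and $x=y(t)+\ell x'$. Then $\tilde\vt=\frac\ell\tau\vt$, where $\vt$ is the transport of $g$ by the rescaled flow. On $B_R$ and on its image under this flow, the rescaled velocity equals $u[\vt]+b+e$, where
\[
b=\frac\tau\ell\big(\tilde b(t,y+\ell x')-\tilde b(t,y)\big),\qquad e=\frac\tau\ell\,\tilde e(t,y+\ell x').
\]
We have $b(t',0)=0$, $\nrm{\nb b}_\infty\le C\tau$ and $\nrm e_{L^1L^2}\le C\nu\ell^{-2}$. So Proposition \ref{prop:stir} applies.

Let $f=\tht(\tau t_*)$. We obtain a family of nested rectangles in $B(x_0,2r)$ whose sides sweep out four strips of width $\ell/5$. The boundary of each rectangle contains at least $(m/10)^n-4$ disjoint segments across which, by \eqref{eq:close}, $f$ changes by at least $\frac\ell\tau m^{-C_0}-4\nu\ge\ell$.

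Since $\sigma p>1$, the one-dimensional Morrey inequality gives $(\operatorname{osc}_Jf)^p\le C[f]_{W^{\sigma,p}(J)}^p$ on segments $J$ of length at most $1$. The right-hand side is superadditive over disjoint segments of a line. Furthermore, the integral of $[\,\cdot\,]^p_{W^{\sigma,p}(\bbR)}$ over a family of parallel lines is controlled by the $p$th power of the $W^{\sigma,p}(\bbR^2)$ norm. We apply these facts to $f$, cut off outside $B(x_0,4r)$, and integrate over the family of rectangles. This gives
\[
\nrm f_{W^{\sigma,p}(B)}^p\ge C^{-1}\ell^{p+1}\big((m/10)^n-4\big)\ge C^{-1}m^{n-L(p+1)},
\]
which exceeds $M^p$ for large $m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Lag}]
Let $B$ be a ball with rational center and radius, let $M$ be a positive integer, and let $\sigma,p$ be rational with $\frac1p<\sigma<1$. Denote by $\mathcal F\subset X$ the set of data that admit a Lagrangian solution in $B$ on $[0,1/M]$ with speed $M$ and with
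\[
\nrm\tht_{L^\infty_tL^2_x}\le M,\qquad\sup_{t\le1/M}\nrm{\tht(t)}_{W^{\sigma,p}(B)}\le M .
\]
There are countably many such sets. Every datum that violates the conclusion of the theorem belongs to one of them, as one sees by shrinking the ball and slightly decreasing $\sigma$ and $p$. By Baire's theorem, it suffices to show that each $\mathcal F$ is nowhere dense.

Any nonempty open subset of $X$ contains some $\tht_*\in C_c^\infty$. For some $1<s<2$, it also contains all smooth, compactly supported functions that are close enough to $\tht_*$ in $H^s$. Let $x_0$ be the center of $B$ and let $c=\tht_*(x_0)$. Take $\chi\in C_c^\infty(B_8)$ with $\chi=1$ on $B_4$. The function
\[
\tht_{**}=\tht_*+(c-\tht_*)\chi\big((x-x_0)/r\big)
\]
equals $c$ on $B(x_0,4r)$, and $\nrm{\tht_{**}-\tht_*}_{H^s}\le Cr^{2-s}$. Choose $r$ small, with $B(x_0,8r)\subset B$, and then choose $\tilde g$ small by Proposition \ref{prop:local}. The datum $\tht_{**}+\tilde g$ lies in the given open set, and no datum within distance $\nu$ of it in $L^\infty$ belongs to $\mathcal F$. Since $X$ embeds continuously in $L^\infty$, the set $\mathcal F$ is nowhere dense.

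The final assertion of the theorem follows from $C^\gmm(B)\subset W^{\sigma,p}(B)$ for $\sigma<\gmm$, on taking $p$ large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:weak} and Corollary \ref{cor:reg}]
Let $\tht_0$ be as in Theorem \ref{thm:Lag}. If either statement failed, Lemma \ref{lem:Lag} would produce a Lagrangian solution in a smaller ball which is bounded in a H\"older space. This contradicts Theorem \ref{thm:Lag}.
\end{proof}

To obtain the datum in Remark \ref{rem}, take disjoint balls $B(x_j,8r_j)$, $j\ge2$, shrinking to the origin. In the $j$th ball apply Proposition \ref{prop:local} with $c=0$, $M=j$, $s=2-\frac1j$ and $\nrm{\tilde g_j}_{H^s}\le2^{-j}$. Let $(\sigma,p)$ run through every admissible rational pair infinitely often. The hypothesis of that proposition involves the datum only inside the $j$th ball, so $\tht_0=\sum_j\tilde g_j$ has the required properties.

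\subsection{Discussions}

We end with three questions that the argument does not settle.

\subsubsection*{Weak solutions below $C^{1/2}$.}
The error $k^{1-2\gmm}$ in Lemma \ref{lem:Lag} bounds the rate at which level sets can reconnect at scale $1/k$. For $\gmm\le\frac12$ it does not tend to zero, and the stirred filaments might break up into droplets. By Theorem \ref{thm:Lag}, a H\"older continuous weak solution from a generic datum would have to be non-Lagrangian in every ball. We do not know whether such solutions exist.

\subsubsection*{Sobolev regularity below $H^{1/2}$.}
Lemma \ref{lem:top} counts filaments but does not say where they lie. They could be packed into a set of very small area, which $W^{\sigma,p}$ does not detect when $\sigma<\frac1p$. For passive scalars, all Sobolev regularity can be lost \cite{ACM}. The same conclusion for SQG would require mixing on a set of substantial area.

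\subsubsection*{Critical data.}
The pair must complete many turns in a short time, which requires a large gradient initially. This is affordable in $H^s$ precisely because of the factor $\ell^{2-s}$ in Proposition \ref{prop:local}. Whether a comparable loss occurs from $H^2$ or from $C^1$ cannot be decided by this construction.

\end{document}
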